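\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\ug}{{\underline{\gamma}}}
\newcommand{\olog}{\omega^{\mathrm{log}}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}

\title[Stable homotopy virtual cycles]{Stable homotopy virtual cycles for quantum singularity theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

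\begin{document}
\begin{abstract}
We lift the Fan-Jarvis-Ruan-Witten virtual cycles, in all genera and all sectors, to stable homotopy classes with values in smash products of suspended Milnor fibers. The lifts satisfy the gluing axioms and a new fixed point axiom. They give integral classes, for which we find a closed formula modulo the degree of a homogeneous singularity, and which are nonzero in infinitely many genera where the rational classes vanish.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}

In this paper, we show that the virtual cycles of Fan-Jarvis-Ruan-Witten (FJRW for short) theory are defined over the sphere spectrum, and we study the resulting classes over the integers.

\subsection{Background and motivation}
Let $w:\CC^N\to\CC$ be a nondegenerate quasi-homogeneous polynomial with a finite group $G$ of symmetries (cf. \S\ref{S2.1}). Following Witten \cite{Witt}, one would like to count the solutions of
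\[ \bar\partial x+\overline{dw(x)}=0, \]
where $x$ is a section of the spin bundle $\cV=\oplus_i\cL_i$ on a $G$-spin curve. The answer is a class on the moduli stack $S$ of rigidified spin curves, which depends on an insertion at each marking. At a marking of type $\gamma\in G$, the insertion is a cohomology class of a pointed space $\MM_\gamma$, the suspension of the Milnor fiber of $w$ on the subspace fixed by $\gamma$. The marking is narrow if this subspace is zero, and broad otherwise.

For narrow markings, Chang, Li and Li \cite{CLL} obtained the class from the cosection localization of Kiem and Li \cite{KLc}. Three methods are known which also cover broad markings. Fan, Jarvis and Ruan \cite{FJR} perturb Witten's equation. Polishchuk and Vaintrob \cite{PV} use matrix factorizations, and Favero and Kim \cite{FK} extended their method to gauged linear sigma models. Kiem and Li \cite{KLq} use intersection homology, and Chang, Kiem and Li \cite{CKL} proved that this last theory is an integral transformation with an algebraic kernel.

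Each method needs rational or complex coefficients to produce cohomology classes. The first relies on multivalued perturbations, the second on the Chern character, and the third on the decomposition theorem. Matrix factorizations do retain $K$-theoretic information (see also \cite{CO}). Yet the insertions lie in a lattice, the Milnor lattice, and this lattice comes from a space. It is natural to ask whether the whole theory exists at the level of spaces. Bauer and Furuta \cite{BF} answered the corresponding question for the Seiberg-Witten equation, and Abouzaid, McLean and Smith \cite{AMS} defined Gromov-Witten invariants in generalized cohomology theories. We know of no such refinement for Witten's equation.

Our main result is the construction of a canonical stable homotopy class
\begin{equation}\label{e1}
\Theta_{g,\ug}:\Sph^{R\pi_*\cV}\lra \MM_{\gamma_1}\wedge\cdots\wedge\MM_{\gamma_n}
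\end{equation}
over $S$, for every genus $g$ and type $\ug=(\gamma_1,\cdots,\gamma_n)$ (cf. Theorem \ref{main}). It has the following properties.
\begin{enumerate}
\item The axioms of FJRW virtual cycles on concavity, sums of singularities, forgetting tails and gluing hold as homotopies (cf. Theorem \ref{axioms}).
\item In complex cohomology, \eqref{e1} induces the classes of \cite{KLq,CKL} (cf. Theorem \ref{comp}).
\item The fixed part of \eqref{e1} under a finite group is again a class of the same kind. It is that of the fixed subspace if the group acts on the singularity, and that of the quotient curve if the group acts on the curve (cf. Theorem \ref{fixed}).
\end{enumerate}
In particular, an element $\alpha$ of the tensor product of the Milnor lattices gives a class in every complex oriented cohomology theory of $S$. We write $\theta_{g,\ug}(\alpha)\in H^*(S,\ZZ)$ for the integral one.

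\subsection{Construction of virtual cycles by Witten maps}
Resolve $R\pi_*\cV$ by vector bundles $[M\xrightarrow{\beta}F]$. Let $q:M\to B$ be the evaluation at the markings, where $B$ is the sum of the fixed subspaces, and let $w_B$ be the potential on $B$. The residue theorem gives a cosection $\sigma:M\to F^\vee$ with
\begin{equation}\label{e2}
\langle\sigma(m),\beta m\rangle=w_B(qm).
\end{equation}
A Hermitian metric turns $\sigma$ into a map $\sigma^\sharp:M\to F$, and $\beta m=\sigma^\sharp(m)$ is a finite dimensional form of Witten's equation. By \eqref{e2}, a solution has $w_B(qm)=|\beta m|^2$. One deduces that a nonzero solution is sent by $q$ into $\{\RE w_B>0\}$, which retracts onto the Milnor fiber. Hence $(\beta-\sigma^\sharp,q)$ is a map of pairs, and it defines \eqref{e1}. We do not have to perturb $w$ or resolve its zero locus.

The class is canonical because we allow $\sigma$ to be merely continuous. We only require \eqref{e2} and prescribe $\sigma$ on the holomorphic sections that vanish at the markings. These conditions define a convex set, and the axioms are proved by straight line homotopies.

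For narrow markings, the idea of adding a conjugate cosection to the section is Witten's, and it underlies the analytic descriptions of the localized virtual cycle in \cite{KLc,CLL}. The identity \eqref{e2} is due to \cite{PV}. The idea of keeping a map instead of its zero locus is from \cite{BF}.

\subsection{Fixed points and integral classes}
Property (3) yields information about torsion, in the manner of Smith theory. We give two applications.

The first is a closed formula in all genera and all sectors. If $w$ is homogeneous of degree $d$ and $\alpha$ is invariant under the $d$-th roots of unity, then
\begin{equation}\label{e3}
\theta_{g,\ug}(\alpha)\equiv \varepsilon(\alpha)\,c_k(-R\pi_*\cV)\pmod d
\end{equation}
when the class has degree $2k$, while classes of odd degree vanish modulo $d$. Here $\varepsilon$ is an explicit surjection onto $\ZZ/d$. A weighted version holds for every cyclic group of diagonal symmetries acting freely on $\CC^N-0$ (cf. Theorem \ref{modd}). Gu\'er\'e \cite{Gue} earlier used finite symmetries to obtain congruences for $K$-theoretic Gromov-Witten invariants of hypersurfaces.

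The second application links different genera. For a prime $p\equiv1$ modulo $|G|$, the classes of genus $(p-1)/2$ determine all the genus zero three point numbers modulo $p$. It follows that every singularity of central charge at least $3$, for instance the quintic, has nonzero torsion classes in infinitely many genera (cf. Theorem \ref{torsion}). Cyclic symmetries of a genus zero curve play a similar role in the theory of quantum Steenrod operations (cf. \cite{SW}).

Our construction is topological. We do not claim that the integral classes are induced by algebraic cycles, and we do not discuss higher coherences among the homotopies in (1).

\subsection{Layout}
In \S\ref{S2}, we collect the facts we need about Milnor fibers and spin curves. In \S\ref{S3}, we construct \eqref{e1}. In \S\ref{S4}, we verify the axioms. In \S\ref{S5}, we compare our classes with those of \cite{KLq,CKL}. In \S\ref{S6}, we prove the fixed point theorem and its applications.

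\subsection{Notation and convention}
Stacks are separated Deligne-Mumford stacks of finite type over $\CC$, with the classical topology. The cohomology of a stack is that of its homotopy type, so the integral cohomology of $BH$ is the group cohomology of $H$. We write $H_*(-)$ for Borel-Moore homology with complex coefficients.

Suppose that a continuous map of bundles over a stack is subject to fiberwise affine conditions. If solutions exist locally, then one exists globally: average over the local groups and use a partition of unity on the coarse space. We call this \emph{patching}.

The smash product of two pairs is
\[ (X,X')\wedge(Y,Y')=(X\times Y,\ X'\times Y\cup X\times Y'), \]
and a pair stands for its mapping cone. For a vector bundle $M$, we put $\Sph^M=(M,M-0)$. Over a base, all products, maps and homotopies are fiberwise.

\section{Spin curves and Milnor fibers}\label{S2}

In this section, we fix the setting, following \cite{FJR,PV} and \cite[\S2]{CKL}. We then isolate the part of it which our construction uses.

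\subsection{Hypersurface singularities}\label{S2.1}
Let $w:\CC^N\to\CC$ be quasi-homogeneous of weight $1$, where $x_i$ has rational weight $0<q_i\le\frac12$. We assume that $w$ is nondegenerate in the sense of \cite{FJR}; in particular $0$ is its only critical point. Let $G_w$ be the finite group of diagonal symmetries of $w$. We fix a subgroup $G\le G_w$ which contains $J=(e^{2\pi iq_1},\cdots,e^{2\pi iq_N})$. The central charge is $\hat c=\sum_i(1-2q_i)$.

For a vector space or vector bundle $B$ with a function $w_B$, we put
\[ B^+=\{\RE w_B>0\},\qquad \MM(B)=(B,B^+). \]
A direct sum always carries the sum of the functions. The identity is then a map of pairs
\begin{equation}\label{TS}
\MM(B_1\oplus B_2)\lra\MM(B_1)\wedge\MM(B_2).
\end{equation}

Suppose $B=\CC^m$ and $w_B$ is quasi-homogeneous with an isolated singularity. Then $B^+$ is the product of a half plane and the Milnor fiber $w_B^{-1}(1)$. By \cite{Mil}, $\MM(B)$ is homotopy equivalent to a wedge of $m$-spheres; it is $S^0$ if $m=0$. For such spaces, \eqref{TS} induces an isomorphism in integral cohomology by the Thom-Sebastiani theorem \cite{Mas}.

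For $\gamma\in G$, let $B_\gamma\subset\CC^N$ be the fixed subspace with the restriction of $w$, and let $\MM_\gamma=\MM(B_\gamma)$. For $\ug\in G^n$, we write
\[ B_\ug=\bigoplus_jB_{\gamma_j},\qquad m=\dim B_\ug,\qquad \Lambda_\ug=H^m(\MM(B_\ug),\ZZ)\cong\bigotimes_j\Lambda_{\gamma_j}. \]
We call $\Lambda_\gamma$ the \emph{Milnor lattice}. The state space of \cite{FJR} is $\oplus_\gamma(\Lambda_\gamma\otimes\CC)^G$. As $\MM(B_\ug)$ is a wedge of $m$-spheres, $\Lambda_\ug$ is also its $m$-th stable cohomotopy group. Hence it maps to $h^m(\MM(B_\ug))$ for every multiplicative cohomology theory $h$.

\subsection{Moduli of spin curves}\label{S2.2}
Let $S=S_{g,\ug}$ be the stack of rigidified stable $G$-spin curves of genus $g$ and type $\ug$. It is smooth and proper of dimension $3g-3+n$, with projective coarse space. By \cite{Kre}, it has the resolution property.

The universal twisted curve $\pi:C\to S$ carries a bundle $\cV=\oplus_{i=1}^N\cL_i$, and the spin structure turns $w$ into a fiberwise polynomial map $w:\cV\to\olog_C$. At the $j$-th marking, the rigidification identifies the invariant part of the fiber of $\cV$ with $B_{\gamma_j}$, and the residue of $w$ with $w|_{B_{\gamma_j}}$.

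If $\gamma_j$ acts on $x_i$ by $e^{2\pi ia_{ij}}$ with $0\le a_{ij}<1$, the Riemann-Roch formula reads
\begin{equation}\label{RR}
\chi(\cL_i)=1-g+(2g-2+n)q_i-\sum_ja_{ij}.
\end{equation}

There is a forgetful morphism $S_{g,(\ug,J)}\to S_{g,\ug}$. It removes the stack structure at the last marking, pushes the bundle forward, and contracts the component which becomes unstable, if any. The resulting map of curves $c:C'\to C$ satisfies $Rc_*\cV'=\cV$, and it preserves the evaluations and residues at the remaining markings.

\subsection{Landau-Ginzburg curves}\label{S2.3}
The group $G$ plays no part in the construction, so we work in the following generality.

\begin{defi}\label{LG}
Let $T$ be a stack with the resolution property. An \emph{LG curve} $(C,\cV,w)$ over $T$ consists of
\begin{enumerate}
\item a family $\pi:C\to T$ of twisted curves, possibly disconnected or unstable, with an unordered set $\Sigma\subset C$ of markings;
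\item a vector bundle $\cV$ on $C$;
\item a morphism $w:\cV\to\olog_C$ of total spaces over $C$, such that on each fiber of $\cV$ we have $w(0)=0$ and the critical locus of $w$ is $\{0\}$.
\end{enumerate}
\end{defi}

This includes spin curves for nonabelian finite groups, and families of polynomials.

The vector bundle $B=\pi_*(\cV|_\Sigma)$ is the sum of the invariant parts of the fibers at the markings. Let $w_B:B\to\CC$ be the sum of the residues of $w$. At an invariant vector, $dw$ is an invariant functional, so it vanishes as soon as it vanishes on the invariant part. Hence $0$ is the only critical point of $w_B$ on each fiber of $B$. Restriction to $\Sigma$ gives a morphism
\[ \mathrm{ev}:R\pi_*\cV\lra B. \]

Let $C$ now denote a fiber, and let $x\in H^0(C,\cV)$ satisfy $\mathrm{ev}(x)=0$. Then $dw(x)$ vanishes along $\Sigma$, so it is a section of $\cV^\vee\otimes\omega_C$. By Serre duality, it defines a functional
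\begin{equation}\label{lam}
\lambda(x):H^1(C,\cV)\lra\CC,\qquad \lambda(x)[f]=-\Res_D\langle dw(x),f\rangle .
\end{equation}
Here a class is represented by a principal part $f\in H^0(\cV(D)|_D)$ along a divisor $D$ which avoids the nodes and markings. By Definition \ref{LG}(3), $\lambda(x)\ne0$ whenever $x\ne0$.

\section{Stable homotopy virtual cycles}\label{S3}

In this section, we attach a stable homotopy class to every LG curve $(C,\cV,w)$ over $T$.

\subsection{Resolutions}\label{S3.1}
A \emph{resolution} is a complex $K=[M\xrightarrow{\beta}F]$ of algebraic vector bundles in degrees $0$ and $1$, with an isomorphism $K\cong R\pi_*\cV$ in the derived category. A \emph{morphism} of resolutions is a chain map compatible with these isomorphisms. At each point of $T$, the kernel and cokernel of $\beta$ are $H^0(C,\cV)$ and $H^1(C,\cV)$.

An \emph{evaluation} on $K$ is a continuous linear map $q:M\to B$ which is locally of the form $q_0+h\beta$, where $q_0$ is an algebraic chain map representing $\mathrm{ev}$ and $h:F\to B$ is continuous and linear. On an affine chart, $q_0$ exists and is unique up to chain homotopy. By patching, evaluations exist, and any two differ by $h\beta$ for a global $h$.

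\begin{lemm}\label{res}
There is a resolution with a surjective algebraic evaluation. Any two resolutions receive surjective morphisms from a third.
\end{lemm}
\begin{proof}
By the resolution property, finitely many morphisms from $R\pi_*\cV$ to complexes of bundles in degrees $0,1$ can be represented by chain maps from a single bounded above complex $L$ of bundles. Since $R\pi_*\cV$ is perfect of amplitude $[0,1]$, the truncation $\tau_{\ge0}\tau_{\le1}L$ is a resolution, and the chain maps pass to it.

For the first claim, apply this to $\mathrm{ev}$, add the complex $[B\xrightarrow{\id}B]$, and extend the evaluation by the identity of $B$. For the second, apply it to the isomorphisms with two resolutions $K_1,K_2$, and add the complex $[M_1\oplus M_2\xrightarrow{\id}M_1\oplus M_2]$ with its obvious maps to $K_1$ and $K_2$. The resulting morphisms are surjective in degree $0$ and bijective on $H^1$, hence surjective.
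\end{proof}

Let $u:K'\to K$ be a surjective morphism. Its kernel is $[U\xrightarrow{\id}U]$ for a bundle $U$. A continuous linear retraction $r:F'\to U$ gives isomorphisms
\begin{equation}\label{split}
(u,r\beta'):M'\cong M\oplus U,\qquad (u,r):F'\cong F\oplus U,
\end{equation}
under which $\beta'=\beta\oplus\id_U$. The retractions form a convex set, so \eqref{split} is canonical up to homotopy.

\begin{defi}\label{stable}
A \emph{stable homotopy class} $\Theta:\Sph^{R\pi_*\cV}\to\MM(B)$ over $T$ assigns to each resolution $K$ a homotopy class of maps
\[ \Theta_K:\Sph^M\lra\Sph^F\wedge\MM(B) \]
over $T$, such that $\Theta_{K'}=\Theta_K\wedge\id_{\Sph^U}$ under \eqref{split} for every surjective morphism $K'\to K$. Two such assignments are identified if they agree on one resolution.
\end{defi}

By Lemma \ref{res}, this identification is an equivalence relation, and a single $\Theta_K$ determines $\Theta$. Note that maps over $T$ are equivariant for the automorphism groups of the points of $T$.

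\subsection{Admissible cosections}\label{S3.2}

\begin{defi}\label{adm}
Let $q$ be an evaluation on $K$ and let $\sigma:M\to F^\vee$ be a continuous map over $T$. The pair $(q,\sigma)$ is \emph{admissible} if
\begin{enumerate}
\item[(A)] $\langle\sigma(m),\beta m\rangle=w_B(qm)$ for all $m\in M$;
\item[(B)] whenever $\beta m=0$ and $qm=0$, the functional $\sigma(m)$ is the composite of $F\to H^1(C,\cV)$ with $\lambda(m)$.
\end{enumerate}
The pair is \emph{nondegenerate} if it satisfies \textup{(A)}, and $\sigma(m)\neq0$ for every $m\ne0$ with $\beta m=0$ and $qm=0$.
\end{defi}

Admissible pairs are nondegenerate. We record a consequence of (A). If $\beta m=0$, then $w_B(qm)=0$. Apply (A) to $m+tm'$, divide by $t$ and let $t\to0$. This gives
\begin{equation}\label{der}
\langle\sigma(m),\beta m'\rangle=\langle dw_B(qm),qm'\rangle\qquad\text{for }m\in\ker\beta,\ m'\in M.
\end{equation}

The basic example is the following \emph{residue model}. Locally on $T$, choose a relative effective divisor $D\subset C$, supported on disjoint sections away from the nodes and markings, such that $R^1\pi_*\cV(D)=0$. Then
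\[ K_D=[\pi_*\cV(D)\xrightarrow{\beta}\pi_*(\cV(D)|_D)] \]
is a resolution, and restriction to $\Sigma$ is an evaluation $q_D$. After shrinking $T$, choose a linear map $f\mapsto\hat f$ which lifts principal parts to sections of $\cV(D)$ on a neighborhood of $D$. We put
\begin{equation}\label{model}
\langle\sigma_D(m),f\rangle=-\Res_D\int_0^1\bigl\langle dw(m-t\,\widehat{\beta m}),\hat f\,\bigr\rangle\,dt .
\end{equation}
For $f=\beta m$, the integral equals $w(m)-w(m-\widehat{\beta m})$, and the last term is regular along $D$. The residue theorem for the meromorphic section $w(m)$ of $\olog_C$ now gives
\[ \langle\sigma_D(m),\beta m\rangle=-\Res_Dw(m)=w_B(q_Dm). \]
If $\beta m=0$ and $q_Dm=0$, then \eqref{model} reduces to \eqref{lam}. Thus $(q_D,\sigma_D)$ is admissible.

\begin{prop}\label{exist}
Let $K$ be a resolution.
\begin{enumerate}
\item If $u:K'\to K$ is a morphism and $(q,\sigma)$ is admissible, then so is the pair $(qu,\,u^\vee\circ\sigma\circ u)$ on $K'$.
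\item Every evaluation on $K$ belongs to an admissible pair.
\item Any two admissible pairs on $K$ are joined by a continuous path of admissible pairs.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows directly from the definition. For the rest, let $(q,\sigma)$ be admissible and let $h:F\to B$ be continuous and linear. For $0\le t\le1$, put
\begin{equation}\label{shift}
q_t=q+th\beta,\qquad \sigma_t(m)=\sigma(m)+\int_0^t dw_B(q_sm)\circ h\,ds .
\end{equation}
The integral pairs with $\beta m$ to give $w_B(q_tm)-w_B(qm)$. It vanishes if $\beta m=0$ and $qm=0$. Hence $(q_t,\sigma_t)$ is admissible.

Locally on $T$ there is a morphism $u:K\to K_D$, and a given evaluation $q$ has the form $q_Du+h\beta$. By (1) and \eqref{shift}, $q$ belongs to an admissible pair locally. For fixed $q$, conditions (A) and (B) are affine in $\sigma$, so (2) follows by patching.

Given two admissible pairs, we use \eqref{shift} to move the first until the evaluations agree. We then join the two cosections by a segment. This proves (3).
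\end{proof}

\subsection{Witten maps}\label{S3.3}
Choose Hermitian metrics on $F$ and $B$, linear in the first variable. Define $\sigma^\sharp:M\to F$ by $\langle\sigma(m),f\rangle=(f,\sigma^\sharp(m))$.

Let $\xi$ be the fiberwise gradient of $\RE w_B$, and let $\varrho_t$ be the flow of the bounded vector field $\xi/(1+|\xi|^2)$. As $\xi$ vanishes only at $0$, we have
\begin{equation}\label{flow}
\RE w_B(\varrho_tb)>\RE w_B(b)\qquad\text{for }t>0,\ b\ne0 .
\end{equation}
The flow is needed only when the evaluation is not surjective.

\begin{lemm}\label{wit}
Let $(q,\sigma)$ be nondegenerate. Suppose that $t>0$, or that $t=0$ and $q$ is surjective. Then
\[ \Phi(m)=\bigl(\beta m-\sigma^\sharp(m),\ \varrho_t(qm)\bigr) \]
is a map of pairs $\Sph^M\to\Sph^F\wedge\MM(B)$.
\end{lemm}
\begin{proof}
Suppose $\beta m=\sigma^\sharp(m)$ and $\RE w_B(\varrho_tqm)\le0$. We have to show that $m=0$. By (A),
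\[ w_B(qm)=|\beta m|^2\ge0 . \]
Since the flow does not decrease $\RE w_B$, we get $\beta m=0$, $\sigma(m)=0$ and $w_B(qm)=0$.

If $t>0$, then $qm=0$ by \eqref{flow}. If $q$ is surjective, then $dw_B(qm)=0$ by \eqref{der}, and again $qm=0$. Nondegeneracy now gives $m=0$.
\end{proof}

We call $\Phi$ the \emph{Witten map} of $(q,\sigma)$. A continuous family of data as in Lemma \ref{wit} gives a homotopy of Witten maps.

\begin{theo}\label{main}
The Witten maps of admissible pairs define a stable homotopy class
\[ \Theta(C,\cV,w):\Sph^{R\pi_*\cV}\lra\MM(B) \]
over $T$, which depends only on the LG curve.
\end{theo}
\begin{proof}
Fix a resolution $K$. By Proposition \ref{exist}, admissible pairs exist and any two are joined by a path. The metrics and the times $t>0$ form convex sets. Hence the homotopy class $\Theta_K$ of $\Phi$ is well defined. When $q$ is surjective, we may move $t$ to $0$ without changing it.

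Let $K'\to K$ be surjective. Pull back an admissible pair by Proposition \ref{exist}(1), and make the splitting of $F'$ in \eqref{split} orthogonal. The Witten map on $K'$ is then $\Phi\times\id_U$, as Definition \ref{stable} requires.
\end{proof}

For the universal spin curve over $S_{g,\ug}$, we have $B=S\times B_\ug$. Composing with \eqref{TS}, we obtain the class $\Theta_{g,\ug}$ in \eqref{e1}. We call it the \emph{stable homotopy virtual cycle}.

\subsection{Classes in oriented cohomology theories}\label{S3.4}
Let $h$ be a complex oriented multiplicative cohomology theory, with Thom classes $\tau$. Let $\chi$ be the rank of $R\pi_*\cV$. By the Thom isomorphism, the equation
\begin{equation}\label{theta}
\Phi^*(\tau_F\times\alpha)=\tau_M\cdot\theta^h(\alpha)
\end{equation}
defines an $h^*(T)$-linear map
\[ \theta^h:h^*(B,B^+)\lra h^{*-2\chi}(T). \]
It is independent of all choices, by Theorem \ref{main} and the multiplicativity of Thom classes. For spin curves, we get
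\[ \theta^h_{g,\ug}:\Lambda_\ug\lra h^{m-2\chi}(S_{g,\ug}). \]
We omit the superscript for ordinary cohomology.

\section{The axioms}\label{S4}

In this section, we prove that the axioms of FJRW virtual cycles (cf. \cite[\S4.1]{FJR}) already hold for $\Theta$.

We first fix the notation for gluing. Suppose $C\to T$ has a node $\mathfrak n$ along all of $T$, with ordered branches. Let $\nu:\wt C\to C$ be the normalization at $\mathfrak n$, with the two preimages added to the markings. Then $(\wt C,\nu^*\cV,w)$ is an LG curve. Let $B_\circ=\pi_*(\cV|_{\mathfrak n})$. The residues on the two branches are opposite, so the bundle attached to the markings of $\wt C$ is
\[ \wt B=B\oplus B_\circ\oplus B_\circ,\qquad w_{\wt B}(b,b_+,b_-)=w_B(b)+w_\circ(b_+)-w_\circ(b_-). \]
If the right side has positive real part, then $b_+\ne b_-$ or $b\in B^+$. Hence we have a map of pairs
\[ \delta:\MM(\wt B)\lra\MM(B)\wedge\Sph^{B_\circ},\qquad (b,b_+,b_-)\mapsto(b,\,b_+-b_-). \]
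We also have the normalization triangle
\begin{equation}\label{tri}
R\pi_*\cV\lra R(\pi\nu)_*\nu^*\cV\lra B_\circ\lra R\pi_*\cV[1].
\end{equation}

\begin{theo}\label{axioms}
The classes $\Theta(C,\cV,w)$ have the following properties.
\begin{enumerate}
\item \textup{(Base change)} They commute with pullbacks and with isomorphisms of LG curves.
\item \textup{(Concavity)} If $H^0(C,\cV)=0$ on every fiber, then $\Theta$ is represented by the zero section of $R^1\pi_*\cV\oplus B$. If $B=0$ and $R\pi_*\cV$ has a resolution with $\beta=0$, then $\Theta$ is represented by $x\mapsto-\lambda(x)^\sharp$.
\item \textup{(Sums)} For a disjoint union of two LG curves, or for the sum $(C,\cV_1\oplus\cV_2,w_1+w_2)$ of two LG curves, the composite of $\Theta$ with \eqref{TS} is $\Theta_1\wedge\Theta_2$.
\item \textup{(Forgetting tails)} The class $\Theta_{g,(\ug,J)}$ is the pullback of $\Theta_{g,\ug}$ by the forgetful morphism.
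\item \textup{(Gluing)} With the identification given by \eqref{tri}, we have
\[ \delta\circ\Theta(\wt C,\nu^*\cV,w)=\Theta(C,\cV,w)\wedge\id_{\Sph^{B_\circ}} . \]
\end{enumerate}
\end{theo}

Property (1) includes the invariance under permutations of the markings and under deformations of $w$. The node in (5) may be separating or not, and narrow or broad.

\begin{proof}
Resolutions, admissible pairs and metrics can be pulled back, which proves (1). In both cases of (2), the stated map is the Witten map for the obvious resolution.

For (3), choose resolutions with surjective evaluations, and take $t=0$. The direct sum of two admissible pairs is admissible, and its Witten map is $\Phi_1\times\Phi_2$.

For (4), consider the map $c:C'\to C$ of \S\ref{S2.2}. The two curves have the same complex $R\pi_*\cV$. Since $B_J=0$, they also have the same $B$, $w_B$ and $\mathrm{ev}$. The map $c$ is an isomorphism over a dense open subset of each fiber of $C$. Taking $D$ in this subset, we see from \eqref{lam} that the functionals $\lambda(x)$ agree. Hence the two curves have the same admissible pairs.

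Part (5) is Proposition \ref{glue} below.
\end{proof}

To make (5) precise, use Lemma \ref{res} to choose a resolution $\wt K=[\wt M\xrightarrow{\beta}F]$ for $\wt C$ with a surjective algebraic evaluation $(q,q_+,q_-)$. Let
\[ M=\ker(q_+-q_-),\qquad K=[M\xrightarrow{\beta}F]. \]
The triangle of the exact sequence $0\to K\to\wt K\to B_\circ\to0$ is isomorphic to \eqref{tri}, by an isomorphism extending the given ones on $\wt K$ and $B_\circ$. Any such isomorphism makes $K$ a resolution for $C$, with surjective evaluation $q|_M$. Choose a continuous splitting $\wt M=M\oplus B_\circ$ whose second projection is $q_+-q_-$.

\begin{prop}\label{glue}
We have $(\id_{\Sph^F}\wedge\delta)\circ\Theta_{\wt K}=\Theta_K\wedge\id_{\Sph^{B_\circ}}$.
\end{prop}
\begin{proof}
Complete the two evaluations to admissible pairs, with cosections $\wt\sigma$ on $\wt K$ and $\sigma$ on $K$. We take $t=0$ in all Witten maps. The pair $(q|_M,\wt\sigma|_M)$ satisfies (A), because $q_+=q_-$ on $M$. We claim that
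\[ \sigma_s=(1-s)\,\wt\sigma|_M+s\,\sigma,\qquad 0\le s\le1, \]
is nondegenerate for every $s$.

Condition (A) is clear. Let $x\in M$ be nonzero with $\beta x=0$ and $qx=0$. It is a section of $\cV$ on a fiber $C$, and its value at the node is $b=q_+x=q_-x$.

Suppose $b=0$. Then (B) applies on both curves. The formulas \eqref{lam} for $C$ and $\wt C$ are the same, so $\wt\sigma(x)=\sigma(x)$, and this functional is nonzero.

Suppose $b\ne0$. By \eqref{der} for $\wt K$, we have
\begin{equation}\label{node}
\langle\wt\sigma(x),\beta m'\rangle=\langle dw_\circ(b),\,q_+m'-q_-m'\rangle\qquad\text{for }m'\in\wt M .
\end{equation}
Thus $\wt\sigma(x)$ descends to $F/\beta M=H^1(C,\cV)$, and its composite with the connecting map $\partial:B_\circ\to H^1(C,\cV)$ of \eqref{tri} is $dw_\circ(b)$.

We apply the same observation to a residue model of the single curve $\wt C$, with $D$ so large that its evaluation is surjective. The kernel of $q_+-q_-$ is then $H^0(C,\cV(D))$, and \eqref{model} restricts to the cosection of the residue model of $C$. The value of the latter at $x$ is $\lambda(x)$. Hence $\lambda(x)\circ\partial=dw_\circ(b)$ as well. By (B) for $\sigma$, we conclude that $\sigma_s(x)\circ\partial=dw_\circ(b)\ne0$ for all $s$. This proves the claim.

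By the claim, the Witten map $\Phi'$ of $(q|_M,\wt\sigma|_M)$ represents $\Theta_K$. For $0\le s\le1$, consider the map
\[ M\oplus B_\circ\lra F\oplus B\oplus B_\circ,\qquad (m,y)\mapsto\bigl((\beta-\wt\sigma^\sharp)(m,sy),\ q(m,sy),\ y\bigr). \]
It is a map of pairs, because its last entry is $y$ and on $y=0$ it equals $(\Phi',0)$. For $s=1$ it represents the left side of the proposition, and for $s=0$ the right side.
\end{proof}

In cohomology, gluing takes its familiar form. Suppose that $\wt C$ is a rigidified spin curve, so that $B_\circ=T\times B_\gamma$ for some $\gamma\in G$. Pull back the Thom class of $B_\gamma$ by $(b_+,b_-)\mapsto b_+-b_-$. By \eqref{TS}, we obtain the class of the diagonal
\[ \Delta\in H^*(B_\gamma,\{\RE w>0\};\ZZ)\otimes H^*(B_\gamma,\{\RE w<0\};\ZZ). \]
Its value on a product of two relative cycles is their intersection number, up to sign. This pairing is unimodular, since the variation operator is an isomorphism (cf. \cite[\S2]{AGV}).

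\begin{coro}\label{cor}
Let $\alpha\in\Lambda_\ug$.
\begin{enumerate}
\item For every complex oriented theory $h$, we have $\theta^h_C(\alpha)=\theta^h_{\wt C}(\alpha\otimes\Delta)$, with the same unimodular tensor $\Delta$.
\item Let $P$ be the total Steenrod operation modulo a prime $p$, and let $Q$ be the multiplicative class with $Q(L)=1+c_1(L)^{p-1}$ on line bundles. Then
\[ P\,\theta_{g,\ug}(\alpha)=\theta_{g,\ug}(\alpha)\cdot Q(-R\pi_*\cV). \]
\item For every smooth projective variety $T$ over $S_{g,\ug}$, we have
\[ \int_T\theta_{g,\ug}(\alpha)\,\mathrm{td}(R\pi_*\cV)\,\mathrm{td}(T)\in\ZZ . \]
\end{enumerate}
\end{coro}
\begin{proof}
Part (1) follows from Proposition \ref{glue} and \eqref{theta}, because $\delta^*(\alpha\times\tau_{B_\circ})=\alpha\otimes\Delta$.

Since $\MM(B_\ug)$ is a wedge of $m$-spheres, $P\alpha=\alpha$. Applying $P$ to \eqref{theta} and using $P\tau_F=\tau_FQ(F)$ and $P\tau_M=\tau_MQ(M)$, we obtain (2).

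For (3), take $h$ to be complex $K$-theory and apply the Chern character to \eqref{theta}. This gives $\mathrm{ch}\,\theta^h(\alpha)=\theta(\alpha)\,\mathrm{td}(R\pi_*\cV)$. By the Riemann-Roch theorem, the integral is the index of a topological $K$-theory class on $T$.
\end{proof}

\section{Comparison}\label{S5}

In this section, we show that $\Theta_{g,\ug}$ lifts the classes of \cite{KLq,CKL}. Let $S=S_{g,\ug}$, $B=B_\ug$ and $Z=w_B^{-1}(0)$.

We recall their construction. By \cite[\S4.2]{PV}, there are a resolution $[M\xrightarrow{\beta}F]$, a surjective algebraic evaluation $q$ and an algebraic cosection $\sigma$ which satisfy (A). This cosection is a chain level lift of the morphism given by $w$ and the trace map of Serre duality. On a section $x$ vanishing at the markings, it induces the functional Serre dual to $dw(x)$.

Let $Y=q^{-1}(Z)$, and let $E$ be the pullback of $F$ to $Y$, with the section $s$ given by $\beta$. Then $\sigma\circ s=0$ on $Y$. Let $\jmath:\fZ\to Y$ be the inclusion of the zero locus of $\sigma$. Let $\rho:\wt Y\to Y$ be a proper morphism, an isomorphism over $Y-\fZ$, such that $\sigma$ induces a surjection $\rho^*E\to\cO(-\wt\fZ)$ for a Cartier divisor $\wt\fZ$. Denote the kernel by $E_0$, and the canonical section of $\cO(\wt\fZ)$ by $t_{\wt\fZ}$.

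Let $\epsilon$ be the map from intersection homology to Borel-Moore homology. For $\xi\in I\!H_*(Y)$, one writes $\epsilon(\xi)=\rho_*\zeta+\jmath_*\eta$, where $\zeta$ agrees with $\epsilon(\xi)$ over $Y-\fZ$. The cosection localized Gysin map of \cite[Theorem 3.2]{KLq} is
\begin{equation}\label{KL}
s^!_\sigma(\xi)=\eta\cap e(E,s)-\rho_*\bigl(\zeta\cap e(E_0,\rho^*s)\cap e(\cO(\wt\fZ),t_{\wt\fZ})\bigr)\in H_*(S).
\end{equation}
Here $e(-,-)$ is the pullback of the Thom class by a section. The theory of \cite{KLq} is obtained by pushing the classes $s^!_\sigma q^*(v)$, for $v\in I\!H_m(Z)$, forward to $\overline M_{g,n}$. By \cite[\S5]{CKL}, these classes are also the values of the integral transformation whose kernel is the algebraic virtual cycle constructed there.

Let $\alpha_v\in\Lambda_\ug\otimes\CC$ be the image of $\epsilon(v)$ under
\[ H_m(Z)\cong H^m(B,B-Z;\CC)\lra H^m(B,B^+;\CC). \]
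The map $\epsilon$ is onto $H_m(Z)$ by \cite[\S2]{KLq}. Hence, by the Wang sequence of the Milnor fibration, every monodromy invariant class is of the form $\alpha_v$. This includes all the insertions of the FJRW theory.

\begin{theo}\label{comp}
For $v\in I\!H_m(Z)$, we have
\[ [S]\cap\theta_{g,\ug}(\alpha_v)=s^!_\sigma\,q^*(v)\in H_*(S). \]
Hence the stable homotopy virtual cycles induce the cohomological field theory of \cite{KLq,CKL}.
\end{theo}
\begin{proof}
The pair $(q,\sigma)$ satisfies (B) up to a constant $c\in\CC^*$, which reflects the conventions in Serre duality. Let $(q,\sigma')$ be admissible. The cosection $(1-z)\sigma'+z\sigma$ is nondegenerate whenever $1-z+zc\ne0$, and there is a path of such $z\in\CC$ from $0$ to $1$. So we may compute $\theta_{g,\ug}$ with the Witten map $\Phi=(s-\sigma^\sharp,q)$.

Let $a\in H^m(B,B-Z;\CC)$ be dual to $\epsilon(v)$. Since $q$ is smooth, $q^*a$ is dual to $\epsilon(q^*v)\in H_*(Y)$. On $Y$, the sections $s$ and $\sigma^\sharp$ are orthogonal, and $s-\sigma^\sharp$ vanishes exactly along $S$. Taking the cap product of \eqref{theta} with $[M]$, we find
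\begin{equation}\label{cap}
[S]\cap\theta_{g,\ug}(\alpha_v)=\epsilon(q^*v)\cap e(E,s-\sigma^\sharp).
\end{equation}

Write $\epsilon(q^*v)=\rho_*\zeta+\jmath_*\eta$. As $\sigma^\sharp=0$ on $\fZ$, the contribution of $\eta$ to \eqref{cap} is $\eta\cap e(E,s)$.

On $\wt Y$, we have an orthogonal splitting $\rho^*E=E_0\oplus L$ with $L\cong\cO(-\wt\fZ)$. The section $\rho^*s$ lies in $E_0$ and $\rho^*\sigma^\sharp$ lies in $L$. The restriction of $\rho^*\sigma$ to $L$ is the section $t_{\wt\fZ}$ of $L^\vee$. The map $L^\vee\to L$, $\ell\mapsto-\ell^\sharp$, is conjugate linear and so reverses the orientation. Therefore
\[ \rho^*e(E,s-\sigma^\sharp)=-e(E_0,\rho^*s)\cup e(\cO(\wt\fZ),t_{\wt\fZ}). \]
By the projection formula, \eqref{cap} equals \eqref{KL} with $\xi=q^*v$. For $m\le2$, \cite{CKL} replaces $Z$ by its normalization, and the projection formula gives the same conclusion.
\end{proof}

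\section{Fixed points}\label{S6}

In this section, we determine the fixed parts of $\Theta$ and draw two conclusions about the integral classes.

\subsection{The fixed point theorem}\label{S6.1}
Let a finite group $H$ act on an LG curve over $T$, trivially on $T$. This is the same as an LG curve over $T\times BH$. The resolutions, admissible pairs, metrics and homotopies of \S\ref{S3} are then $H$-equivariant. Restricting the Witten maps to the invariant subbundles, we obtain a stable homotopy class $\Theta^H$ over $T$, represented by
\[ \Phi^H:\Sph^{M^H}\lra\Sph^{F^H}\wedge\MM(B^H). \]

An \emph{$H$-cover} of $C$ is a finite morphism $f:C'\to C$ of families of twisted curves, with an action of $H$ on $C'$ over $C$, such that
\begin{enumerate}
\item[(i)] $f$ is an $H$-torsor away from the nodes and markings, and the markings of $C'$ are the preimages of those of $C$;
\item[(ii)] $(f_*\cO_{C'})^H=\cO_C$, and pullback of forms gives $f^*\olog_C\cong\olog_{C'}$.
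\end{enumerate}

\begin{theo}\label{fixed}
Let $(C,\cV,w)$ be an LG curve over $T$.
\begin{enumerate}
\item If $H$ acts on $\cV$ over $C$ and preserves $w$, then
\[ \Theta(C,\cV,w)^H=\Theta(C,\cV^H,w|_{\cV^H}). \]
\item If $f:C'\to C$ is an $H$-cover, then
\[ \Theta(C',f^*\cV,f^*w)^H=\Theta(C,\cV,w). \]
\end{enumerate}
\end{theo}
\begin{proof}
Let $(q,\sigma)$ be an admissible pair on a resolution $K$ over $T\times BH$. For $m\in M^H$, the functional $\sigma(m)$ is invariant. Hence $\sigma^\sharp(m)$ lies in $F^H$, and it is dual to the restriction $\sigma^H(m)$ of $\sigma(m)$ to $F^H$. Likewise, the gradient flow preserves $B^H$ and restricts to the gradient flow there. Thus $\Phi^H$ is given by the formula in Lemma \ref{wit} for the pair $(q^H,\sigma^H)$ on $K^H$.

In case (1), $dw$ is invariant at an invariant vector, so $(C,\cV^H,w|_{\cV^H})$ is an LG curve. The complex $K^H$ is a resolution for it, and $B^H$ is its bundle at the markings. Conditions (A) and (B) restrict to the same conditions for $(q^H,\sigma^H)$. This proves (1).

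In case (2), we have $(f_*f^*\cV)^H=\cV$, so $K^H$ is a resolution for $C$. Let $B'$ and $B$ be the bundles at the markings of $C'$ and $C$. Pullback identifies $B$ with $(B')^H$. The sum of the residues of a pulled back form over a fiber of $f$ is $|H|$ times the original residue. Therefore
\[ w_{B'}|_B=|H|\,w_B,\qquad \lambda(f^*x)\circ f^*=|H|\,\lambda(x). \]
It follows that $(q^H,\sigma^H)$ is admissible for $(C,\cV,|H|w)$.

More generally, $(q^H,\frac{c}{|H|}\sigma^H)$ is admissible for $(C,\cV,cw)$ for every $c>0$, and $\MM(B)$ does not depend on $c$. Moving $c$ from $|H|$ to $1$ gives the homotopy required in (2).
\end{proof}

Write $M=M^H\oplus M^{\mathrm{mov}}$ and $F=F^H\oplus F^{\mathrm{mov}}$. Let $\theta$ be the map \eqref{theta} over $T\times BH$. Let $\theta^{\mathrm{fix}}$ be the corresponding map for the LG curve on the right side of Theorem \ref{fixed}, with the trivial action of $H$. Restricting \eqref{theta} to $M^H$, we obtain
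\begin{equation}\label{loc}
e(M^{\mathrm{mov}})\cdot\theta(\alpha)=e(F^{\mathrm{mov}})\cdot\theta^{\mathrm{fix}}(\alpha|_{B^H})\in H^*(T\times BH,\ZZ)
\end{equation}
for every equivariant class $\alpha$.

\subsection{A closed formula}\label{S6.2}
Let $H=\mu_e\le G_w$ be a cyclic group acting freely on $\CC^N-0$. It acts on $x_i$ with a weight $k_i\in(\ZZ/e)^\times$.

The cohomology of $\MM(B_\ug)$ is concentrated in degree $m$. Hence each $\alpha\in\Lambda_\ug^H$ has a unique equivariant lift $\alpha_H\in H^m_H(B_\ug,B_\ug^+;\ZZ)$. Let $t\in H^2(BH,\ZZ)$ be the first Chern class of the standard character. For $m$ even, we define $\varepsilon(\alpha)\in\ZZ/e$ by restricting to the origin:
\[ \alpha_H|_0\equiv\varepsilon(\alpha)\,t^{m/2}\pmod e. \]
For $m$ odd, we have $\alpha_H|_0=0$ because $H^m(BH,\ZZ)=0$.

\begin{theo}\label{modd}
Let $\alpha\in\Lambda_\ug^H$. If $m$ is odd, then $\theta_{g,\ug}(\alpha)\equiv0$ modulo $e$. If $m$ is even, then $\varepsilon:\Lambda_\ug^H\to\ZZ/e$ is surjective, and in $H^*(S_{g,\ug},\ZZ/e)$ we have
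\[ \theta_{g,\ug}(\alpha)=\varepsilon(\alpha)\sum_{j_1+\cdots+j_N=\frac m2-\chi}\ \prod_{i=1}^Nk_i^{-\chi(\cL_i)-j_i}\,c_{j_i}(-R\pi_*\cL_i). \]
\end{theo}
\begin{proof}
Let $H$ act on $\cL_i$ with weight $k_i$. Choose $K$ to be a direct sum of resolutions of the complexes $R\pi_*\cL_i$, with these weights. Then $K^H=0$ and $B^H=0$, so \eqref{loc} becomes
\[ e(M)\cdot\theta(\alpha_H)=e(F)\cdot\alpha_H|_0\quad\text{on }S\times BH . \]

Let $A=H^*(S,\ZZ/e)$. The cohomology $H^*(S\times BH,\ZZ/e)$ is a free $A[t]$-module on $1$ and a class of degree one from $BH$. Let $\vartheta\in A[t]$ be the coefficient of $1$ in $\theta(\alpha_H)$. By base change, the constant term of $\vartheta$ is $\theta_{g,\ug}(\alpha)$ modulo $e$.

The polynomial $e(M)\in A[t]$ has a unit as its leading coefficient, so it is invertible in $A((t^{-1}))$. Hence $\vartheta=0$ for $m$ odd. For $m$ even, we get
\[ \vartheta=\varepsilon(\alpha)\,t^{m/2}\,\frac{e(F)}{e(M)}
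=\varepsilon(\alpha)\,t^{m/2}\prod_{i=1}^N\ \sum_{j\ge0}(k_it)^{-\chi(\cL_i)-j}\,c_j(-R\pi_*\cL_i). \]
The constant term is the stated formula.

It remains to prove that $\varepsilon$ is surjective, which is clear for $m=0$. For $m>0$, consider the exact sequence
\[ H^m_H(B_\ug,B_\ug^+;\ZZ)\lra H^m(BH,\ZZ)\lra H^m_H(B_\ug^+,\ZZ). \]
As $H$ acts freely on the Milnor fiber, the last group is the $m$-th cohomology of a smooth affine variety of dimension $m-1$. It vanishes by the Andreotti-Frankel theorem.
\end{proof}

If $w$ is homogeneous of degree $d$, we may take $H=\langle J\rangle$ and $k_i=1$. This gives \eqref{e3}.

\subsection{Torsion classes in higher genus}\label{S6.3}
Let $\ug\in G^3$ be the type of a genus zero spin curve, and suppose that the classes $\theta_{0,\ug}(\alpha)$ have degree zero. Fix a point of $S_{0,\ug}$, and let $\langle\alpha\rangle\in\ZZ$ be the value of $\theta_{0,\ug}(\alpha)$ there. By Theorem \ref{comp}, for $G$-invariant insertions these integers are the three point numbers of the theory, up to sign.

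\begin{theo}\label{torsion}
Let $p$ be a prime with $p\equiv1$ modulo $|G|$, and let $g=(p-1)/2$.
\begin{enumerate}
\item There are a morphism $\imath:B\mu_p\to S_{g,\ug}$ and a unit $u\in(\ZZ/p)^\times$ such that
\[ \imath^*\theta_{g,\ug}(\alpha)\equiv u\,\langle\alpha\rangle\,t^{g\hat c}\pmod p\qquad\text{for all }\alpha\in\Lambda_\ug . \]
\item The one point class $\theta_{g,(J^{-1})}(1)\in H^{2g\hat c}(S_{g,(J^{-1})},\ZZ)$ is nonzero. If $\hat c\ge3$, it is a torsion class.
\end{enumerate}
\end{theo}
\begin{proof}
Let $C$ be the chosen spin curve, with markings over $0,1,\infty\in\mathbb P^1$. Let $f:C'\to C$ be the normalization of the pullback to $C$ of the cyclic cover $y^p=z(z-1)$. It is a $\mu_p$-cover of genus $g$, totally ramified at the three markings.

At a marking with stabilizer $\mu_r$, the map $f$ is given in charts by $z'\mapsto (z')^p$. Since $p\equiv1$ modulo $r$, it is an isomorphism on the marked gerbes. Hence the pullback of the spin structure has type $\ug$. The pullbacks of the rigidifications become rigidifications once we rescale each $x_i$ by $p^{q_i}$, to account for the factor $p$ in the residues. This rescaling acts trivially on $\Lambda_\ug$. All these data come from $C$, so they are $\mu_p$-invariant and define $\imath$.

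The group $\mu_p$ acts trivially on $B$. By Theorem \ref{fixed}(2) and \eqref{loc},
\[ e(M^{\mathrm{mov}})\cdot\imath^*\theta_{g,\ug}(\alpha)=e(F^{\mathrm{mov}})\cdot\langle\alpha\rangle . \]
Modulo $p$, both Euler classes are nonzero multiples of powers of $t$, and multiplication by $t$ is injective. By \eqref{RR}, passing from genus $0$ to genus $g$ lowers $\chi$ by $g\hat c$. So $\theta_{g,\ug}(\alpha)$ has degree $2g\hat c$, and (1) follows.

For (2), take $\ug=(J^{-1},J,J)$. In genus zero, each $\cL_i$ has $\chi(\cL_i)=0$ by \eqref{RR}, so its pushforward to $\mathbb P^1$ is $\cO(-1)$. Thus $R\pi_*\cV=0$ and $\langle1\rangle=1$. By (1), $\theta_{g,\ug}(1)\ne0$. By Theorem \ref{axioms}(4), this class is the pullback of $\theta_{g,(J^{-1})}(1)$, which is therefore nonzero.

The stack $S_{g,(J^{-1})}$ has real dimension $6g-4$. If $\hat c\ge3$, its rational cohomology vanishes in degree $2g\hat c$, and so the class is torsion.
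\end{proof}

By Dirichlet's theorem, Theorem \ref{torsion} applies in infinitely many genera. For the quintic with $G=\langle J\rangle$, the first case is $p=11$. It gives a nonzero class of degree $30$ on a moduli stack of genus $5$ spin curves whose real dimension is $26$.

\end{document}
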